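\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\V}{\mathcal V}
\newcommand{\Kr}{\mathcal K}
\newcommand{\Mo}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\norm}[1]{\Vert #1\Vert}

\begin{document}

\title[The optimal $p$-variation calculus under the Kreiss condition]
{The optimal matrix-valued $p$-variation calculus for Kreiss bounded semigroups and operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

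\begin{abstract}
Let $K>1$ and $\alpha_K=1-(K-\sqrt{K^2-1})^2$. Suppose that $-A$ generates a $C_0$-semigroup with Kreiss constant at most $K$ on a Hilbert space. We prove that, for $p<1/\alpha_K$,
\[
\norm{f(A)}\le C\bigl(\norm f_\infty+v_p(f)\bigr)
\]
for all matrix-valued holomorphic functions whose boundary values have finite $p$-variation $v_p(f)$, with $C$ depending only on $K$ and $p$. The inequality fails for $p=1/\alpha_K$, even for scalar functions. Both statements also hold in discrete time. This extends Arnold's polynomial gap from exponentials and powers to a functional calculus with the optimal exponent. As an application, the worst condition number needed to make an $N\times N$ matrix with Kreiss constant at most $K$ similar to a contraction is $N^{\alpha_K+o(1)}$.
\end{abstract}
\maketitle

\section{Introduction}

The Kreiss condition is a bound on certain rational functions of degree one of an operator. Growth estimates for semigroups and powers are instances of a more general question: which other functions of the operator does this bound control? We study this question on Hilbert spaces, measuring a function by the $p$-variation of its boundary values.

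\subsection*{Background and motivation}

A Kreiss bounded semigroup on a Hilbert space grows at most linearly \cite{EZ}. After logarithmic improvements in \cite{BM,CCEL,Ar22}, Arnold \cite[Theorems 1.1(i) and 1.3(i)]{Ar} showed that Kreiss constant $K$ gives
\begin{equation}\label{eqArnold}
\norm{T_t}\le C(1+t)^{1-\eps},\qquad \eps=\tfrac12\log_2\bigl(1+(2eK)^{-2}\bigr),
\end{equation}
and likewise for the powers of an operator. Coine, Laforge and Ricard \cite{CLR} found another proof of a polynomial gap, and Majdak and Suciu \cite{MS} adapted Arnold's argument to bound the Ces\`aro means. For large $K$, growth exponents close to $1$ do occur \cite{STW,EZ,BM}. The powers of an $N\times N$ matrix can reach the order $N^{1-2/K}$ if $K>\pi+1$ \cite{Nik}, whereas the lower bounds of \cite{CTY} for $K$ near $1$ are subpolynomial.

For more general functions, Vitse \cite{Vi} proved on every Banach space that
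\[
\norm{g(T)}\le CK(1+\deg g)\norm g_\infty
\]
for rational $g$. Sublinear estimates are known in the presence of spectral projections. Nikolski \cite{Nik} treated matrices with unimodular spectrum, and Berkson \cite{Be} obtained a $p$-variation calculus for trigonometrically well-bounded operators on superreflexive spaces. Both rely on the Gurarii--James inequalities for basic sequences.

A Kreiss bounded operator need not have spectral projections. We show that on a Hilbert space it still has a $p$-variation calculus, even for matrix-valued functions, and for each $K$ we find the exact range of $p$.

The proof has two steps. First we write $f$ as the mean of two functions $(1\pm\eps b)^2f_\pm$, where $b$ is an automorphism of the disc. We choose $b$ by Hersch's balancing argument \cite{He}, applied to the $p$-variation of $f$. The variation of $f_\pm$ is then smaller by a factor close to $1-p'\eps^2$, and the parallelogram law bounds the cost of the multipliers. This gives a gain when $\norm f_\infty$ is small. The second step reduces to that case, by rational approximation and Jones' solution of the $\bar\partial$-equation \cite{Jo}.

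\subsection*{Notation and main results}

All operators act on complex Hilbert spaces. We write $\D$ for the unit disc, $\T$ for its boundary, $\CC_+$ for the right half-plane, and $p'$ for the conjugate exponent of $p$. The Kreiss constant of a $C_0$-semigroup $(T_t)_{t\ge0}$ with generator $-A$, and that of an operator $T$, are
\[
\Kr(T):=\sup_{\lambda\in\CC_+}\re\lambda\,\norm{(\lambda+A)^{-1}},
\qquad
\Kr(T):=\sup_{|\lambda|>1}(|\lambda|-1)\norm{(\lambda-T)^{-1}}.
\]
We fix $K>1$ and set
\[
\kappa:=K+\sqrt{K^2-1},\qquad \alpha_K:=1-\kappa^{-2},\qquad p_K:=1/\alpha_K .
\]
Thus $p<p_K$ means $p'>\kappa^2$.

Functions take values in the matrix algebra $M_d$, with the operator norm. \emph{No constant depends on $d$.} For $\phi$ defined on an interval $I$, put
\[
v_p(\phi;I):=\sup_{t_0<\dots<t_n\text{ in }I}\Bigl(\sum_j\norm{\phi(t_j)-\phi(t_{j-1})}^p\Bigr)^{1/p}.
\]
For $f$ on $\T$, let $v_p(f):=v_p(f(e^{i\cdot});[0,2\pi])$. The space $\V_p(\D)$ consists of the functions continuous on $\overline\D$ and holomorphic in $\D$ such that
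\[
\norm f_{\V_p}:=\norm f_\infty+v_p(f)<\infty .
\]
For $T$ on $H$ with $\sigma(T)\subset\overline\D$, we define on $\CC^d\otimes H$
\[
f(T):=\lim_{r\uparrow1}\sum_{k\ge0}r^k\widehat f(k)\otimes T^k .
\]
The existence of this limit in norm is part of our statements. An operator $S$ on $H$ is identified with $I\otimes S$.

Let $\psi(z):=(z-1)/(z+1)$. The space $\V_p(\CC_+)$ consists of the functions $f=g\circ\psi$ with $g\in\V_p(\D)$. Its norm is $\norm f_\infty+v_p(f(i\cdot);\R)$, and $f(A):=g(\psi(A))$. To include exponentials, we also consider functions continuous on $\{\re z\ge0\}$ and holomorphic in $\CC_+$ for which
\[
\norm f_{p,\mathrm{loc}}:=\norm f_\infty+\sup_{\beta\in\R}v_p(f(i\cdot);[\beta,\beta+1])<\infty .
\]
For these, $f(A):=\bigl(f(z)(1+z)^{-2}\bigr)(A)\,(1+A)^2$ on $\CC^d\otimes D(A^2)$.

\begin{thm}\label{thmCont}
Let $1\le p<\infty$.
\begin{enumerate}[(i)]
\item If $p<p_K$, there is $C=C(K,p)$ such that every $C_0$-semigroup with $\Kr(T)\le K$ satisfies
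\[
\norm{f(A)}\le C\norm f_{\V_p},\qquad f\in\V_p(\CC_+).
\]
\item Under the same assumptions there is $C'$, depending also on the semigroup, such that
\[
\norm{T_1f(A)}\le C'\norm f_{p,\mathrm{loc}} .
\]
\item If $p\ge p_K$, there is a norm continuous semigroup with $\Kr(T)\le K$ for which neither inequality holds with any constant, even for scalar rational $f$.
\end{enumerate}
\end{thm}

The choice $f(z)=e^{-tz}$ in (ii) gives $\norm{T_t}=O(t^{1/p})$. This contains \eqref{eqArnold}, because $1-\alpha_K>1/(4K^2)>10\eps$. In discrete time we have the following.

\begin{thm}\label{thmDisc}
Let $1\le p<\infty$.
\begin{enumerate}[(i)]
\item If $p<p_K$, there is $C=C(K,p)$ such that every operator with $\Kr(T)\le K$ satisfies
\[
\norm{f(T)}\le C\norm f_{\V_p},\qquad f\in\V_p(\D).
\]
\item If $p\ge p_K$, there is an operator with $\Kr(T)\le K$ for which no such inequality holds, even for scalar polynomials.
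\end{enumerate}
\end{thm}

At the critical exponent a weaker estimate survives.

\begin{thm}\label{thmCrit}
Let $N\ge1$, and let $f$ be holomorphic in $\CC_+$, respectively in $\D$, with $\norm f_\infty\le1$ and $\norm{f'}_\infty\le N$. For a semigroup, respectively an operator, with $\Kr(T)\le K$,
\[
\norm{T_1f(A)}\le CN^{\alpha_K},\qquad\text{respectively}\qquad\norm{f(T)}\le CN^{\alpha_K},
\]
with $C$ independent of $f$ and $N$. In particular $\norm{T_t}=O(t^{\alpha_K})$ and $\norm{T^N}=O(N^{\alpha_K})$.
\end{thm}

Matrix-valued functions give access to the similarity assertion of the Kreiss matrix theorem, which does not follow with the same exponent from a bound on powers alone.

\begin{cor}\label{corSim}
Let $\Sigma(N,K)$ be the least number such that, for every $N\times N$ matrix with $\Kr(T)\le K$, there is $S$ with $\norm{S^{-1}TS}\le1$ and $\norm S\norm{S^{-1}}\le\Sigma(N,K)$. Then
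\[
\Sigma(N,K)=N^{\alpha_K+o(1)}\qquad(N\to\infty).
\]
\end{cor}

We have not been able to decide whether $\norm{f'}_\infty$ can be replaced by $v_1(f)$ in Theorem \ref{thmCrit}. The results of \cite{Ar} on $L^p$ and UMD spaces are not addressed here.

\subsection*{Organization of the paper}

Section \ref{secPrelim} translates the Kreiss condition into a bound for automorphisms of the disc. Sections \ref{secSelf} and \ref{secApprox} contain the two steps described above, and Section \ref{secCalc} combines them. Section \ref{secCrit} deals with the critical exponent and with Corollary \ref{corSim}. An interpolation lemma is proved in Appendix \ref{appJones}.

\section{Preliminaries}\label{secPrelim}

For $p\le q$ we have $v_q\le v_p$ and
\begin{equation}\label{eqInterp}
v_q(f)\le(2\norm f_\infty)^{1-p/q}\,v_p(f)^{p/q}.
\end{equation}
Composition with an automorphism of $\D$ only moves the point at which the circle is cut, so it at most doubles $v_p$. The function $f_r(z):=f(rz)$ is an average of rotations of $f$, hence $v_p(f_r)\le2v_p(f)$.

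\subsection{M\"obius bounds}

For $\lambda\in\D$ and $\sigma(T)\subset\overline\D$, put
\[
b_\lambda(z):=\frac{z-\lambda}{1-\bar\lambda z},\qquad \Mo(T):=\sup_{\lambda\in\D}\norm{b_\lambda(T)}.
\]
Shields \cite{Sh} observed that $\Mo(T)$ is finite exactly when $\Kr(T)$ is. We need the precise constants. Let $\mathcal R$ be the set of scalar rational functions without poles in $\overline\D$. The first lemma uses a classical averaging of Blaschke products, compare \cite{Fi}.

\begin{lemma}\label{lemRat}
If $\Mo(T)\le\kappa$ and $g\in\mathcal R$, then $\norm{g(T)}\le\kappa^{\deg g}\norm g_\infty$. In particular $\Mo(rT)\le\kappa$ for $0<r<1$.
\end{lemma}

\begin{proof}
Assume $\norm g_\infty<1$ and write $g=P/Q$ in lowest terms. Let $n=\deg g$, $P^*(z)=z^n\overline{P(1/\bar z)}$, and define $Q^*$ likewise. Then $|P^*/Q|<1$ on $\overline\D$. For $\omega\in\T$, the function $(P+\omega Q^*)/(Q+\omega P^*)$ is therefore a Blaschke product of degree at most $n$. Its mean over $\omega$ is $g$.
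\end{proof}

\begin{prop}\label{propMob}
\begin{enumerate}[(i)]
\item A semigroup with $\sigma(A)\subset\{\re z\ge0\}$ has Kreiss constant at most $K$ if and only if $\Mo(\psi(A))\le\kappa$.
\item If $\Mo(T)\le\kappa$, then $\Kr(T)\le K$.
\item If $\Kr(T)\le K$, then
\begin{equation}\label{eqAlmost}
\norm{b_\lambda(T)}\le\kappa+C(K)(1-|\lambda|),\qquad\lambda\in\D.
\end{equation}
For every $\kappa_1>\kappa$ there is an equivalent Hilbert norm in which $\Mo(T)\le\kappa_1$. The constants of equivalence depend only on $K$ and $\kappa_1$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $s:=\sqrt{1-K^{-2}}=(\kappa^2-1)/(\kappa^2+1)$. For vectors $u,v$ and $\rho=sr>0$,
\begin{equation}\label{eqVectors}
\norm{\rho u-v}\le\kappa\norm{\rho u+v}\iff r\norm u\le K\norm{ru+v}.
\end{equation}
Indeed, after squaring, both sides say that $2\rho\re\langle u,v\rangle+s(\rho^2\norm u^2+\norm v^2)\ge0$.

Up to unimodular factors, the functions $b_\lambda\circ\psi$ are the functions $(z+i\beta-\rho)/(z+i\beta+\rho)$ with $\rho>0$ and $\beta\in\R$. Thus (i) is \eqref{eqVectors} with $v=(A+i\beta)u$.

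For (ii), let $\zeta\in\T$ and $A_\zeta:=1-\bar\zeta T$. Lemma \ref{lemRat} gives $\norm{(\rho-A_\zeta)(\rho+A_\zeta)^{-1}}\le\kappa$, and \eqref{eqVectors} gives $r\norm{(r+A_\zeta)^{-1}}\le K$.

For (iii), write $\lambda=a\zeta$ with $0<a<1$, and let $\rho=(1-a)/a$. Then
\[
a\bar\zeta\,b_\lambda(T)=(\rho-A_\zeta)(\rho+A_\zeta)^{-1}-(1-a)\rho(\rho+A_\zeta)^{-1},
\]
whose norm is at most $\kappa+(1-a)K$ by \eqref{eqVectors}. This proves \eqref{eqAlmost} for $|\lambda|\ge\frac12$. For $|\lambda|\le\frac12$, use the Cauchy estimate $\norm{T^n}\le eK(n+1)$.

Now choose $a_0<1$ such that $\norm{b_\lambda(T)}\le\kappa_1$ for $|\lambda|\ge a_0$. Choose $1<R<1/a_0$ such that $|b_\lambda(z)|\le\kappa_1$ for $|\lambda|\le a_0$ and $|z|\le R$. Consider the norm $(\sum_{n\ge0}R^{-2n}\norm{T^nx}^2)^{1/2}$. Passing to it does not increase the norm of an operator commuting with $T$, and it makes $T/R$ a contraction. Von Neumann's inequality then covers $|\lambda|\le a_0$.
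\end{proof}

\subsection{A crude calculus}

Let $\mathcal C$ be the closed convex hull, for locally uniform convergence in $\D$, of the functions $ag$ with $a\in M_d$, $g\in\mathcal R$ and $\norm a\kappa^{\deg g}\norm g_\infty\le1$. Put $[f]:=\inf\{t>0:f\in t\mathcal C\}$. This gauge satisfies the triangle inequality for sums and integrals. Checking on the functions $ag$, we find for scalar $h$ and $\lambda\in\D$ that
\begin{equation}\label{eqGauge}
\norm f_\infty\le[f],\qquad[hf]\le[h][f],\qquad\Bigl[\frac{f-f(\lambda)}{b_\lambda}\Bigr]\le2\kappa[f].
\end{equation}
By Lemma \ref{lemRat},
\begin{equation}\label{eqCrude}
\norm{f(T)}\le[f]\qquad\text{if }\Mo(T)\le\kappa\text{ and }\sigma(T)\subset\D.
\end{equation}
The next lemma is proved in Appendix \ref{appJones}.

\begin{lemma}\label{lemJones}
Let $B$ be a Blaschke product of degree $n\ge1$. Let $u$ be continuous on $\overline\D$ and holomorphic in $\D$, with $\norm u_\infty\le1$. There is $s\in\V_1(\D)$ such that $(u-s)/B$ is holomorphic in $\D$ and
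\[
\norm s_\infty\le C\log(2n),\qquad v_1(s)\le Cn\log(2n),\qquad[s]\le C(n,\kappa),
\]
where $C$ is an absolute constant.
\end{lemma}

\section{The self-improvement}\label{secSelf}

The threshold $p'=\kappa^2$ comes from the following splitting.

\begin{lemma}\label{lemSplit}
Let $1<p<\infty$. There are $\eps_p,C_p>0$ with the following property. If $0<\eps\le\eps_p$, $f\in\V_p(\D)$ and $v_p(f)\le1$, then there are an automorphism $b$ of $\D$ and $f_\pm\in\V_p(\D)$ such that
\begin{gather}
f=\tfrac12(1+\eps b)^2f_++\tfrac12(1-\eps b)^2f_-,\label{eqSplit}\\
\norm{f_\pm}_\infty\le2\norm f_\infty,\qquad v_p(f_\pm)\le1-p'\eps^2+C_p\eps^3+C_p\norm f_\infty .\label{eqGain}
\end{gather}
\end{lemma}

\begin{proof}
We regard functions on $\T$ as functions on $[0,2\pi]$. The function $t\mapsto v_p(f;[0,t])^p$ is continuous \cite[Proposition 5.8]{FV}, and its increment on $[s,t]$ is at least $\norm{f(t)-f(s)}^p$. Add a multiple of Lebesgue measure to its Stieltjes measure. This gives a nonatomic probability measure $\mu$ with $\norm{f(t)-f(s)}^p\le\mu([s,t])$.

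Let $w$ be scalar and continuous. Comparing $w(s)$ and $w(t)$ with the value of $w$ at a point where $|w|$ is least on $[s,t]$, we get
\[
\norm{w(t)f(t)-w(s)f(s)}\le\Bigl(\int_s^t|w|^p\,d\mu\Bigr)^{1/p}+\norm f_\infty v_1(w;[s,t]).
\]
Minkowski's inequality yields
\begin{equation}\label{eqProduct}
v_p(wf)\le\norm w_{L^p(\mu)}+\norm f_\infty v_1(w).
\end{equation}

Since $\mu$ has no atoms, $\lambda\mapsto\int b_\lambda\,d\mu$ extends continuously to $\overline\D$, with value $-\lambda$ on $\T$. It therefore vanishes at some $\lambda\in\D$. Let $b$ be a unimodular multiple of $b_\lambda$ with $\int b^2d\mu\ge0$. The function $\xi:=\re b$ satisfies
\begin{equation}\label{eqBalance}
\int\xi\,d\mu=0,\qquad\int\xi^2\,d\mu\ge\tfrac12 .
\end{equation}
Define the holomorphic functions
\[
f_\pm:=(1\pm\eps b)^{-2}\Bigl(f\pm p'\eps\Bigl(bf+\frac{f-f(\lambda)}b\Bigr)\Bigr).
\]
Then \eqref{eqSplit} holds, and $\norm{f_\pm}_\infty\le2\norm f_\infty$ for small $\eps$. On $\T$,
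\[
f_\pm=w_\pm f\mp\frac{p'\eps\bar b}{(1\pm\eps b)^2}f(\lambda),\qquad w_\pm:=\frac{1\pm2p'\eps\xi}{(1\pm\eps b)^2}.
\]
Both scalar coefficients are uniformly Lipschitz functions of $b$, and $v_1(b)=2\pi$. Hence \eqref{eqProduct} gives $v_p(f_\pm)\le\norm{w_\pm}_{L^p(\mu)}+C_p\norm f_\infty$. Finally,
\[
\log|w_\pm|=\pm2(p'-1)\eps\xi-\eps^2-2(p'^2-1)\eps^2\xi^2+O(\eps^3).
\]
Using $p(p'-1)=p'$, we deduce that
\[
|w_\pm|^p=1\pm2p'\eps\xi-p\eps^2-2p'\eps^2\xi^2+O(\eps^3).
\]
By \eqref{eqBalance} and $p+p'=pp'$, the integral of this function is at most $1-pp'\eps^2+O(\eps^3)$. Taking $p$-th roots proves \eqref{eqGain}.
\end{proof}

For an operator with $\sigma(T)\subset\D$, set
\[
M(\eta):=\sup\{\norm{f(T)}:d\ge1,\ f\in\V_p(\D),\ v_p(f)\le1,\ \norm f_\infty\le\eta\}.
\]
This is finite, being at most $\eta\sum_k\norm{T^k}$.

\begin{prop}\label{propDecay}
Let $1<p<p_K$, $\Mo(T)\le\kappa$ and $\sigma(T)\subset\D$. There are $C,\delta>0$, depending only on $K$ and $p$, such that
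\[
M(\eta)\le C\eta^\delta M(1),\qquad0<\eta\le1 .
\]
\end{prop}

\begin{proof}
For unit vectors $x,y$, we use \eqref{eqSplit}, the Cauchy--Schwarz inequality and the parallelogram law to obtain
\begin{align*}
|\langle f(T)x,y\rangle|&\le\frac12\sum_\pm\norm{f_\pm(T)}\,\norm{x\pm\eps b(T)x}\,\norm{y\pm\eps b(T)^*y}\\
&\le(1+\kappa^2\eps^2)\max_\pm\norm{f_\pm(T)}.
\end{align*}
As $p'>\kappa^2$, we can fix $\eps$, and then $0<\eta_0\le\frac14$, so that
\[
\gamma:=1-p'\eps^2+C_p\eps^3+C_p\eta_0\ge\tfrac12,\qquad\theta:=\gamma(1+\kappa^2\eps^2)<1 .
\]
If $\norm f_\infty\le\eta\le\eta_0$, then $v_p(f_\pm/\gamma)\le1$ and $\norm{f_\pm/\gamma}_\infty\le4\eta$. Thus $M(\eta)\le\theta M(4\eta)$ for $\eta\le\eta_0$. Since $M$ is nondecreasing, iteration gives the result with $4^{-\delta}=\theta$.
\end{proof}

\section{Approximation of functions of bounded $p$-variation}\label{secApprox}

To use Proposition \ref{propDecay}, we must make $f$ uniformly small by subtracting a function covered by \eqref{eqCrude}. Since $\delta$ may be very small, we can afford only logarithmic losses in $v_p$. The first lemma is related to Pekarskii's theorem \cite{Pek} on rational approximation of scalar functions with $f'\in H^1$.

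In this section $f\in\V_p(\D)$ satisfies $\norm f_\infty\le1$ and $v_p(f)\le1$. We fix $0<\eta\le1/e$ and put $L:=\log(1/\eta)$. Constants written $C$ depend only on $p$.

\begin{lemma}\label{lemRational}
There are a Blaschke product $B$ of degree $1\le n\le C\eta^{-p}L^2$ and an $M_d$-valued rational function $h$ such that $Bh$ has no poles in $\overline\D$ and
\[
\sup_\T\norm{f-h}\le2\eta,\qquad v_1(h)\le10n\eta,\qquad[Bh]\le C(\eta,p,\kappa).
\]
\end{lemma}

\begin{proof}
By the map $x\mapsto(x-i)/(x+i)$ we regard $f$ as a function on the closed upper half-plane, continuous at infinity, with $v_p(f;\R)\le1$. For an interval $I$, let $tI$ be the concentric interval of length $t|I|$.

\emph{Step 1: selecting intervals.} Put $E_0=\R$. Suppose that the closed set $E_{j-1}$ contains points $a<b$ with $\norm{f(a)-f(b)}\ge\eta$. Choose such a pair with $\ell_j:=b-a$ least, which is possible by continuity on $\R\cup\{\infty\}$, and set
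\[
I_j:=[a,b],\qquad E_j:=E_{j-1}\setminus\operatorname{int}(2I_j).
\]
If there is no such pair, stop. For $j<j'$, the endpoints of $I_{j'}$ lie outside $\operatorname{int}(2I_j)$. Hence either $2I_j\subset I_{j'}$ or $I_j\cap I_{j'}=\emptyset$.

\emph{Step 2: counting them.} Let $m:=\lceil2\log_2(16/\eta)\rceil$. We claim that, for each selected $I$, the closure of $2^mI\setminus I$ contains an interval across which the increment of $f$ has norm at least $\eta/2\pi$. After an affine change of variable, $I=[-1/R,1/R]$ and $2^mI=[-R,R]$, where $R=2^{m/2}\ge16/\eta$. Put $\tilde f(x):=f(\operatorname{sgn}(x)/R)$. By Cauchy's theorem, $\int_\R f(x)(x+i)^{-2}dx=0$. The integrals of $(x+i)^{-2}$ over the positive and negative half-lines are $-i$ and $i$. Therefore
\[
\eta\le\Bigl\Vert\int_\R\frac{\tilde f(x)-f(x)}{(x+i)^2}\,dx\Bigr\Vert
\le\pi\max_{1/R\le|x|\le R}\norm{\tilde f(x)-f(x)}+\frac8R,
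\]
which proves the claim.

Ordered by inclusion, $I_1,\dots,I_J$ form a forest. Its leaves are disjoint, so there are at most $\eta^{-p}$ of them, and fewer vertices with two or more children. The forest therefore splits into at most $2\eta^{-p}$ chains, in each of which every interval except the smallest has the preceding one as its only child.

Cut each chain into blocks of $m+1$ consecutive intervals and a remainder of at most $m$ intervals. If $I$ and $I'$ are the smallest and largest members of a block, then $2^mI\subset I'$. Any of $I_1,\dots,I_J$ that lies in $I'$ and is not in the block lies in $I$. So the sets $I'\setminus I$ from different blocks are disjoint, and by the claim there are at most $(2\pi/\eta)^p$ blocks. Thus the selection stops after $J\le C\eta^{-p}L$ steps.

\emph{Step 3: the approximant.} For each $j$, choose a maximal subset of $E_{j-1}\setminus E_j$ with mutual distances at least $\ell_j/4$. It has at most $8$ points. List all these points as $x_1,\dots,x_Q$ in order of increasing $j$, so that $Q\le8J$, and put $\rho_i:=\ell_j/2$ if $x_i$ comes from step $j$. Let $k$ be the least integer with $4^{-k}\le\eta/(2Q+2)$; then $1\le k\le CL$. Define
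\[
\phi_i(x):=\frac1{1+((x-x_i)/\rho_i)^{2k}},\qquad h_{Q+1}:=f(\infty),\qquad h_i:=\phi_if(x_i)+(1-\phi_i)h_{i+1},
\]
and $h:=h_1$. All the $h_i$ are bounded by $1$ on $\R$.

Fix $x\in\R$. If $x\in E_{j-1}\setminus E_j$, choose an index $i=i(x)$ from step $j$ with $|x-x_i|<\rho_i/2$. Then $1-\phi_i(x)\le4^{-k}$, and $\norm{f(x)-f(x_i)}<\eta$ by the minimality of $\ell_j$. If $x\in E_J$, put $i(x)=Q+1$. Since $E_J$ is unbounded and the selection has stopped, $\norm{f(x)-f(\infty)}\le\eta$.

For $i<i(x)$, both $x$ and $x_i$ were still available at the step that produced $x_i$. By minimality again, one of the following holds:
\[
|x-x_i|<2\rho_i\ \text{ and }\ \norm{f(x)-f(x_i)}<\eta;
\qquad |x-x_i|\ge2\rho_i\ \text{ and }\ \phi_i(x)\le4^{-k}.
\]
Downward induction on $i$ now gives
\begin{equation}\label{eqPaint}
\norm{h_i(x)-f(x)}\le\eta+2(Q+1)4^{-k}\le2\eta,\qquad i\le i(x).
\end{equation}

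To bound the variation, write
\[
h'=\sum_{i=1}^Q\phi_i'D_i,\qquad D_i:=\bigl(f(x_i)-h_{i+1}\bigr)\prod_{l<i}(1-\phi_l),\qquad\norm{D_i}\le2 .
\]
Suppose that $\rho_i/2\le|x-x_i|<2\rho_i$, so that $i\ne i(x)$. If $i<i(x)$, then $\norm{D_i(x)}\le3\eta$ by \eqref{eqPaint}. If $i>i(x)$, then $\norm{D_i(x)}\le2\cdot4^{-k}\le\eta$. The integral of $|\phi_i'|$ over these $x$ is at most $2$, and over all other $x$ it is at most $4\cdot4^{-k}\le2\eta$. Hence $v_1(h)\le10Q\eta$.

Finally, $h=\sum_{i\le Q+1}a_i\chi_i$, where $\norm{a_i}\le1$ and the $\chi_i$ are scalar rational functions bounded by $1$ on $\R$. They have a common denominator of degree $2kQ$, with $kQ$ zeros in each open half-plane. Return to the disc, and let $B$ have as its zeros the $n=kQ$ zeros that lie in $\D$. If $Q=0$, take $B(z)=z$. Then $[Bh]\le(Q+1)\kappa^{3n}$.
\end{proof}

\begin{prop}\label{propDecomp}
We can write $f=f_0+f_1$ with $f_0,f_1\in\V_p(\D)$ and
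\[
[f_0]\le C(\eta,p,\kappa),\qquad\norm{f_1}_\infty\le C\eta L,\qquad v_p(f_1)\le CL^3 .
\]
\end{prop}

\begin{proof}
Take $B$ and $h$ from Lemma \ref{lemRational}. The holomorphic function $u:=B(f-h)$ is bounded by $2\eta$. After scaling, Lemma \ref{lemJones} gives $s$ with $\norm s_\infty\le C\eta L$ and $v_1(s)\le Cn\eta L$ such that
\[
f_1:=(u-s)/B\qquad\text{and}\qquad f_0:=f-f_1=(Bh+s)/B
\]
are holomorphic. Dividing by the factors of $B$ one at a time, we get $[f_0]\le(2\kappa)^n([Bh]+[s])$ from \eqref{eqGauge}. Also $\norm{f_1}_\infty\le C\eta L$, and $v_1(f_0)\le Cn\eta L$ because $f_0=h+s\bar B$ on $\T$.

The increments over any interval satisfy $\norm{\Delta f_1}\le\norm{\Delta f}+\min(2\norm{f_1}_\infty,\norm{\Delta f_0})$. Consequently
\[
v_p(f_1)\le1+(2\norm{f_1}_\infty)^{1-1/p}v_1(f_0)^{1/p}\le1+Cn^{1/p}\eta L\le CL^3.\qedhere
\]
\end{proof}

\section{The functional calculus}\label{secCalc}

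\subsection{Discrete time}

\begin{proof}[Proof of Theorem \ref{thmDisc}(i)]
We may assume $p>1$. The condition $p<p_K$ persists if $K$ is slightly increased. By Proposition \ref{propMob}(iii), we may therefore assume $\Mo(T)\le\kappa$.

Suppose first that $\sigma(T)\subset\D$. Proposition \ref{propDecomp}, \eqref{eqCrude} and Proposition \ref{propDecay} give
\[
M(1)\le C(\eta,p,\kappa)+CL^3M(\eta)\le C(\eta,p,\kappa)+C(K,p)L^3\eta^\delta M(1).
\]
Choose $\eta$, depending only on $K$ and $p$, so that $C(K,p)L^3\eta^\delta\le\frac12$. As $M(1)$ is finite, $M(1)\le2C(\eta,p,\kappa)$, which is the required estimate.

In general, Lemma \ref{lemRat} lets us apply this to $rT$, so $\norm{f(rT)}\le C\norm f_{\V_p}$ for all $r<1$. Letting $r\to1$ proves the theorem for functions holomorphic near $\overline\D$. For general $f\in\V_p(\D)$, take $p<q<p_K$. By \eqref{eqInterp}, $f_r\to f$ in $\V_q(\D)$. The estimate with exponent $q$ shows that $f(rT)=f_r(T)$ is Cauchy in norm as $r\to1$.
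\end{proof}

By construction, $f\mapsto f(T)$ is multiplicative and has its usual meaning for rational $f$.

\subsection{Continuous time}

The smoothing effect of $T_1$ on a functional calculus is known for $H^\infty$-functions on larger half-planes; see \cite{HR}. Here we use it to localize in frequency.

\begin{proof}[Proof of Theorem \ref{thmCont}(i) and (ii)]
By Proposition \ref{propMob}(i) and (ii), Theorem \ref{thmDisc}(i) applies to $\psi(A)$. This proves (i).

For (ii), fix $\omega\ge1$ larger than the growth bound of the semigroup. Put $g_\beta(z):=(\omega+i\beta+z)^{-1}$ and $R_\beta:=g_\beta(A)$. Plancherel's theorem gives
\[
\int_\R\norm{R_\beta x}^2d\beta\le C\norm x^2,\qquad\int_\R\norm{R_\beta^*y}^2d\beta\le C\norm y^2 .
\]
Since $R_\beta^4x=\frac16\int_0^\infty e^{-(\omega+i\beta)t}t^3T_tx\,dt$, Fourier inversion at $t=1$ yields
\[
\langle T_1x,y\rangle=\frac{3e^\omega}\pi\int_\R e^{i\beta}\langle R_\beta^4x,y\rangle\,d\beta .
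\]
Summing the variations over unit intervals, we find $\norm{fg_\beta^2}_{\V_p}\le C\norm f_{p,\mathrm{loc}}$, uniformly in $\beta$. For $x\in\CC^d\otimes D(A^2)$, multiplicativity gives $R_\beta^4f(A)x=R_\beta\,(fg_\beta^2)(A)\,R_\beta x$. Replacing $x$ by $f(A)x$ in the inversion formula, we obtain
\begin{equation}\label{eqLocal}
\norm{T_1f(A)}\le C\sup_{\beta\in\R}\norm{(fg_\beta^2)(A)}.
\end{equation}
Now (ii) follows from (i).
\end{proof}

Let us check that $f(z)=e^{-tz}$ gives $f(A)=T_t$. The function $e_t(z):=e^{-tz}(1+z)^{-2}$ is $O(1+t)$ in $\V_1$ and depends continuously on $t$ in the uniform norm. By \eqref{eqInterp}, it does so in $\V_p$ for $p>1$. Its Laplace transform in $t$ is the rational function $(\lambda+z)^{-1}(1+z)^{-2}$. Hence $e_t(A)$ and $T_t(1+A)^{-2}$ have the same Laplace transform, and so they coincide.

\section{The critical exponent}\label{secCrit}

For $0<\nu<1$, define $c_j$ by $(1-z)^{-\nu}=\sum_jc_jz^j$. Locally uniformly in $\nu$,
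\begin{equation}\label{eqCoef}
c_j\asymp(j+1)^{\nu-1},\qquad\sum_{i+j=n}c_ic_j\asymp(n+1)^{2\nu-1}.
\end{equation}

\subsection{The upper estimate}

\begin{proof}[Proof of Theorem \ref{thmCrit}]
We start with an operator. Take $\nu=\kappa^{-2}$ and a unit vector $x$, and put
\[
F(\lambda):=\sum_jc_j\bar\lambda^jT^jx,\qquad h(\lambda):=(1-|\lambda|^2)^\nu\norm{F(\lambda)}^2 .
\]
Then $(1-|\lambda|^2)\bar\partial F-\nu\lambda F=\nu b_\lambda(T)F$. Differentiating $h$ and using \eqref{eqAlmost}, we get
\[
\partial\bar\partial h=\nu(1-|\lambda|^2)^{\nu-2}\bigl(\nu\norm{b_\lambda(T)F}^2-\norm F^2\bigr)\le\frac{Ch}{1-|\lambda|}.
\]
Let $\tilde h(r)$ be the mean of $h$ on $|\lambda|=r$. By Green's formula,
\[
\tilde h(r)\le1+C\int_0^r\frac{t\log(1/t)}{1-t}\,\tilde h(t)\,dt\le1+C\int_0^r\tilde h(t)\,dt .
\]
By Gronwall's lemma, $\tilde h(r)=(1-r^2)^\nu\sum_jc_j^2r^{2j}\norm{T^jx}^2$ is bounded. Taking $r^2=n/(n+1)$ gives
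\begin{equation}\label{eqOrbit}
\sum_{j\le n}\norm{T^jx}^2\le Cn^{1+\alpha_K},\qquad n\ge1 .
\end{equation}
The same holds for $T^*$.

We pass to polynomials by a Hankel matrix argument in the spirit of \cite{Pel}. If $P$ has its frequencies in $[n/4,n]$, then
\[
\langle P(T)x,y\rangle=\sum_{j,l\le n}\Bigl\langle\frac{\widehat P(j+l)}{j+l+1}\,T^jx,T^{*l}y\Bigr\rangle .
\]
This Hankel matrix has the symbol $\int_0^1P(tz)\,dt$. Since $\norm{P(tz)}\le t^{n/4}\norm P_\infty$, its norm is at most $4\norm P_\infty/n$. So \eqref{eqOrbit} gives $\norm{P(T)}\le Cn^{\alpha_K}\norm P_\infty$.

The de la Vall\'ee Poussin kernels decompose $f$ as $\sum_{k\ge0}P_k$, where $\deg P_0\le1$, the frequencies of $P_k$ lie in $[2^{k-1},2^{k+1}]$ for $k\ge1$, and $\norm{P_k}_\infty\le C\min(1,2^{-k}N)$. Summing over $k$ proves $\norm{f(T)}\le CN^{\alpha_K}$.

For a semigroup, write $fg_\beta^2=G\circ\psi_\beta$, where $\psi_\beta:=1-2\omega g_\beta$ maps $\CC_+$ conformally onto $\D$. Then $\norm G_\infty\le1$ and $G'\circ\psi_\beta=(f'-2fg_\beta)/2\omega$, so $\norm{G'}_\infty\le2N$. Approximating $G$ by $G_r$ in $\V_q$, with $1<q<p_K$, shows that $(fg_\beta^2)(A)=G(\psi_\beta(A))$. As $\Mo(\psi_\beta(A))\le\kappa$, the discrete estimate and \eqref{eqLocal} finish the proof.
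\end{proof}

\subsection{The examples}

We couple a homogeneous weighted shift (see \cite{BaM}) with its transpose, as in the Foguel--Hankel construction. The coupling is chosen so that it changes $\Mo$ only at second order.

\begin{prop}\label{propExample}
There is $c>0$ such that, for every large $m$, there are an operator $W_m$ with $\Mo(W_m)\le\kappa$ and unit vectors $x,y$ satisfying
\[
\langle W_m^nx,y\rangle\ge c\,m^{-1/2}n^{\alpha_K}\qquad\text{for }n\in\mathcal N:=\{4,8,\dots,2^m\},
\]
and $\langle W_m^nx,y\rangle=0$ for all other $n\ge0$.
\end{prop}

\begin{proof}
Take $\nu:=\kappa^{-2}+1/m$, with $m$ so large that $\nu\le(1+\kappa^{-2})/2$. Constants will depend only on $K$.

\emph{Step 1: the shift.} Let $\mathcal D$ be the space of functions $u=\sum u_jz^j$ with $\norm u^2=\sum|u_j|^2/c_j<\infty$. Its reproducing kernel is $(1-z\bar w)^{-\nu}$. Let $S$ be multiplication by $z$. Then $\sigma(S)\subset\overline\D$, and $S^*S$ is diagonal with entries $(j+1)/(j+\nu)$. Put
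\[
k_\lambda(z):=(1-|\lambda|^2)^{\nu/2}(1-\bar\lambda z)^{-\nu}.
\]
We have $k_\lambda(z)\overline{k_\lambda(w)}(1-b_\lambda(z)\overline{b_\lambda(w)})^{-\nu}=(1-z\bar w)^{-\nu}$. Hence $u\mapsto k_\lambda\cdot(u\circ b_\lambda)$ is unitary, and it intertwines $S$ with $b_\lambda(S)$. It follows that $b_\lambda(S)^*b_\lambda(S)$ equals $1/\nu$ on $\CC k_\lambda$ and is at most $2/(1+\nu)$ on $k_\lambda^\perp$.

\emph{Step 2: the coupling.} For $n\in\mathcal N$ and $0\le j\le n$, put $t_j:=(2j-n)/n$ and
\[
\gamma_n:=\frac{\sum_jt_j^4c_jc_{n-j}}{\sum_jt_j^2c_jc_{n-j}}\in[0,1],\qquad\beta_n(j):=t_j^3-\gamma_nt_j .
\]
Then
\begin{equation}\label{eqBeta}
\sum_j\beta_n(j)(2j-n)c_jc_{n-j}=0,\qquad\beta_n(n)-\beta_n(0)=2(1-\gamma_n)\ge c .
\end{equation}
The lower bound follows from \eqref{eqCoef}, since $\sum_jt_j^2(1-t_j^2)\ge cn$ and $c_jc_{n-j}\ge cn^{2\nu-2}$.

Let $\mathcal D'$ be the dual of $\mathcal D$ and $S'$ the transpose of $S$. Define a finite rank operator $\Gamma:\mathcal D\to\mathcal D'$ and, for $\eps>0$, an operator on $\mathcal D\oplus\mathcal D'$ by
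\[
(\Gamma u)(v):=\sum_{n\in\mathcal N}n^{1-\nu}\sum_{j=0}^n\beta_n(j)u_jv_{n-j},
\qquad
W:=\begin{pmatrix}S&0\\ \eps(\Gamma S-S'\Gamma)&S'\end{pmatrix}.
\]
The operator $W$ is similar to $S\oplus S'$. For $g\in\mathcal R$, the lower left entry of $g(W)$ is $\eps\Delta_g$, where $\Delta_g=\Gamma g(S)-g(S')\Gamma$. Explicitly,
\begin{equation}\label{eqDelta}
(\Delta_gu)(v)=\sum_{n\in\mathcal N}n^{1-\nu}\sum_{i+j+l=n}\widehat g(l)\bigl(\beta_n(i+l)-\beta_n(i)\bigr)u_iv_j .
\end{equation}

\emph{Step 3: we have $\norm{\Delta_{b_\lambda}}\le C$.} Put $\ell:=1/(1-|\lambda|)$ and $d_l:=l|\widehat{b_\lambda}(l)|\le C(l/\ell)e^{-l/\ell}$. Note that $|\beta_n(i+l)-\beta_n(i)|\le6l/n$. By \eqref{eqCoef}, the squared Hilbert--Schmidt norm of the term of index $n$ in \eqref{eqDelta} is at most
\[
Cn^{-2\nu}\sum_{l=1}^nd_l^2\,(n-l+1)^{2\nu-1}.
\]
For $n\le\ell$, this is at most $C(n/\ell)^2$. For $n>\ell$, it is at most $C\ell/n$: use $\sum d_l^2\le C\ell$ on the range $l\le n/2$, and $d_l^2\le C\ell/n$ on the rest. The square roots of these bounds have a bounded sum over dyadic $n$.

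\emph{Step 4: the first order term vanishes.} We have
\[
b_\lambda k_\lambda=-\lambda k_\lambda+\nu^{-1}(1-|\lambda|^2)^{1+\nu/2}\sum_{j\ge1}jc_j\bar\lambda^{j-1}z^j .
\]
Thus the term of index $n$ in $(\Gamma(b_\lambda k_\lambda))(k_\lambda)-(\Gamma k_\lambda)(b_\lambda k_\lambda)$ is a multiple of the sum in \eqref{eqBeta}, and
\begin{equation}\label{eqVanish}
(\Delta_{b_\lambda}k_\lambda)(k_\lambda)=0 .
\end{equation}
Write $b_\lambda(W)=X+\eps Y$ with $X=b_\lambda(S)\oplus b_\lambda(S')$, so that $\norm Y\le C$. Let $E$ be the span of $(k_\lambda,0)$ and $(0,\langle\cdot,b_\lambda k_\lambda\rangle)$. By Step 1, $X^*X$ equals $1/\nu$ on $E$ and is at most $2/(1+\nu)\le1/\nu-c$ on $E^\perp$. The space $XE$ is spanned by $(b_\lambda k_\lambda,0)$ and $(0,\langle\cdot,k_\lambda\rangle)$, so \eqref{eqVanish} says that $YE\perp XE$. If $\xi$ is a unit vector at distance $t$ from $E$, it follows that
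\[
\norm{(X+\eps Y)\xi}^2\le\nu^{-1}-ct^2+C\eps t+C\eps^2\le\nu^{-1}+C_1\eps^2 .
\]
Since $\kappa^2-\nu^{-1}\ge1/m$, the choice $\eps=(C_1m)^{-1/2}$ gives $\Mo(W)\le\kappa$.

Finally, take $W_m=W$, $x=(1,0)$ and $y=(0,\langle\cdot,1\rangle)$. By \eqref{eqDelta}, $\langle W^nx,y\rangle$ equals $2\eps(1-\gamma_n)n^{1-\nu}$ for $n\in\mathcal N$ and vanishes otherwise. For $n\le2^m$ we have $n^{1-\nu}=n^{\alpha_K-1/m}\ge n^{\alpha_K}/2$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thmDisc}(ii) and \ref{thmCont}(iii)]
The Weierstrass sums
\[
P_m(z):=\sum_{k=2}^m2^{-k\alpha_K}z^{2^k}
\]
are uniformly bounded and uniformly $\alpha_K$-H\"older on $\T$. They are therefore bounded in $\V_p(\D)$ for $p\ge p_K$. Proposition \ref{propExample} gives $\norm{P_m(W_m)}\ge c\sqrt m$. By Proposition \ref{propMob}(ii), $T=\bigoplus_mW_m$ has $\Kr(T)\le K$. This proves the discrete assertion.

Next choose $r_m<1$ with $\norm{P_m(r_mW_m)}\ge c\sqrt m/2$, and put
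\[
A_m:=\delta_m(1+r_mW_m)(1-r_mW_m)^{-1},
\]
where $\delta_m>0$ is so small that $\norm{A_m}\le1$. The Kreiss constant of a semigroup is unchanged when its generator is multiplied by a positive number. By Lemma \ref{lemRat} and Proposition \ref{propMob}(i), the bounded operator $A=\bigoplus_mA_m$ therefore gives a semigroup with Kreiss constant at most $K$.

The rational functions $f_m(z):=P_m(\psi(z/\delta_m))$ are bounded in $\V_p(\CC_+)$, hence also for $\norm\cdot_{p,\mathrm{loc}}$. But $f_m(A_m)=P_m(r_mW_m)$, so $\norm{f_m(A)}\to\infty$. As $T_1$ is invertible, $\norm{T_1f_m(A)}\to\infty$ too.
\end{proof}

\subsection{Similarity to contractions}

We use Paulsen's theorem \cite[Chapter 9]{Pa}: if $\norm{u(T)}\le\Sigma\norm u_\infty$ for all matrix-valued polynomials $u$, then $T$ is similar to a contraction by a similarity of condition number at most $\Sigma$.

\begin{proof}[Proof of Corollary \ref{corSim}]
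Let $T$ be an $N\times N$ matrix with $\Kr(T)\le K$, and let $p<p_K$ and $r<1$. Let $B$ be the Blaschke product of degree $N$ whose zeros are the eigenvalues of $rT$, so that $B(rT)=0$. Given a matrix-valued polynomial $u$ with $\norm u_\infty\le1$, take $s$ from Lemma \ref{lemJones}. By Theorem \ref{thmDisc}(i) and \eqref{eqInterp},
\[
\norm{u(rT)}=\norm{s(rT)}\le C\norm s_{\V_p}\le CN^{1/p}\log(2N).
\]
Apply Paulsen's theorem, normalize the similarities to have norm one, and take a limit point as $r\to1$. This gives $\Sigma(N,K)\le CN^{1/p}\log(2N)$.

For the lower bound, take $W_m,x,y$ from Proposition \ref{propExample}. Let $H_0$ and $H_1$ be the closed spans of the vectors $W_m^nx$ with $n\ge0$ and with $n>2^m$, respectively. Both are invariant under $W_m$ and its resolvents outside $\overline\D$, and $y\perp H_1$. The operator induced on $H_0/H_1$ acts in dimension at most $2^m+1$ and has Kreiss constant at most $K$. Its $2^m$-th power has norm at least $cm^{-1/2}2^{m\alpha_K}$, which is then a lower bound for $\Sigma(N,K)$ for every $N>2^m$.
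\end{proof}

\appendix
\section{Proof of the interpolation lemma}\label{appJones}

We insert Jones' kernel \cite{Jo} into an area form of Hermite's interpolation formula. The resulting formula is linear in $u$ with a scalar kernel, which is why the constants do not depend on $d$.

\begin{proof}[Proof of Lemma \ref{lemJones}]
Let $d^2\mu$ denote area measure on $\D$, and put
\[
d\tau(\mu):=\Bigl(\frac{1-|B(\mu)|^2}{1-|\mu|^2}\Bigr)^2d^2\mu,\qquad d\sigma(\mu):=(1-|\mu|^2)\,d\tau(\mu).
\]
Hardy's inequality on the disc, applied to $1-|B|^2$, gives an estimate of Dyn'kin's type (compare \cite{Dy}):
\[
\tau(\D)\le4\int_\D\bigl|\nabla|B|^2\bigr|^2\le16\int_\D|B'|^2=16\pi n .
\]
By the Schwarz--Pick lemma, $|B'|(1-|B|^2)\,d^2\mu\le d\sigma$. Set $\Lambda:=2\pi(\log n+16)$ and
\[
U_\lambda(z):=\int_{|\mu|\ge|\lambda|}\frac{1+\bar\mu z}{1-\bar\mu z}\,d\sigma(\mu),
\qquad
G_\lambda(z):=\frac{1-|\lambda|^2}{1-\bar\lambda z}\exp\frac{U_\lambda(\lambda)-U_\lambda(z)}\Lambda .
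\]
Then $G_\lambda(\lambda)=1$. Since $1-|\lambda\mu|^2\le2(1-|\lambda|^2)$ for $|\mu|\ge|\lambda|$,
\begin{equation}\label{eqCarleson}
\re U_\lambda(\lambda)\le2\int_\D\bigl(1-|b_\lambda(\mu)|^2\bigr)\,d\tau(\mu)\le\Lambda .
\end{equation}
For the last inequality, the set where $1-|b_\lambda|^2<1/n$ contributes at most $16\pi$ to the integral. On its complement, we bound $\tau$ by the invariant measure $(1-|\mu|^2)^{-2}d^2\mu$, which contributes $\pi\log n$.

Define
\[
s(z):=\int_\D\frac{B(z)G_\lambda(z)-B(\lambda)}{z-\lambda}\,d\omega(\lambda),
\qquad d\omega:=\frac2\pi\,u\,\overline{B'}\,(1-|B|^2)\,d^2\lambda .
\]
The variation of $\omega$ is at most $\sigma$.

The function $U_\lambda$ is an integral against $\tau$ of rational functions of degree at most one, each bounded by $4$. So it is continuous on $\overline\D$, and $[U_\lambda]\le64\pi\kappa n$. By \eqref{eqGauge} and \eqref{eqCarleson}, the kernel defining $s$, as a function of $z$, has gauge at most $C(n,\kappa)/(1-|\lambda|^2)$. Hence $[s]\le C(n,\kappa)$, and $s$ is continuous on $\overline\D$ by dominated convergence.

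Replacing $G_\lambda$ by $1$ changes $s$ by $B$ times a holomorphic function. The function $\bar B(2-|B|^2)$ equals $1/B$ on $\T$, and its $\bar\partial$-derivative is $2\overline{B'}(1-|B|^2)$. Thus, for $z\in\D$, Stokes' formula gives
\[
\int_\D\frac{B(z)-B(\lambda)}{z-\lambda}\,d\omega(\lambda)
=\frac1{2\pi i}\int_\T\frac{B(\lambda)-B(z)}{\lambda-z}\,\frac{u(\lambda)}{B(\lambda)}\,d\lambda .
\]
The right side is $u(z)$ minus $B(z)$ times a Cauchy integral. Therefore $(u-s)/B$ is holomorphic.

Now let $z\in\T$. Stokes' formula for $\lambda\mapsto u(1-|B|^2)^2/(z-\lambda)$, which vanishes at the boundary, shows that $\int B(\lambda)(z-\lambda)^{-1}d\omega(\lambda)=0$. Hence
\[
s(z)=B(z)\int_\D J_\lambda(z)\,d\omega(\lambda),\qquad J_\lambda(z):=\frac{G_\lambda(z)}{z-\lambda}.
\]
With $P_\lambda(z):=(1-|\lambda|^2)/|1-\bar\lambda z|^2$, inequality \eqref{eqCarleson} gives
\[
|J_\lambda(z)|\le e\,P_\lambda(z)\exp\Bigl(-\frac1\Lambda\int_{|\mu|\ge|\lambda|}P_\mu(z)\,d\sigma(\mu)\Bigr).
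\]
Taking the inner integral as a new variable, we obtain
\[
\int_\D|J_\lambda(z)|\,d\sigma(\lambda)\le e\int_0^\infty e^{-t/\Lambda}dt=e\Lambda .
\]
So $\norm s_\infty\le e\Lambda$. Finally, on $\T$,
\[
|J_\lambda'|\le|J_\lambda|\Bigl(\frac2{1-|\lambda|}+\frac D\Lambda\Bigr),\qquad D(z):=\int_\D\frac{2\,d\sigma(\mu)}{|1-\bar\mu z|^2}.
\]
We have $\int_\T|J_\lambda|\,|dz|\le2\pi e$ and $\int_\T D\,|dz|=4\pi\tau(\D)$. Integrating against $|dz|\,d\sigma(\lambda)$ gives $v_1(s\bar B)\le C\tau(\D)\le Cn$. We conclude that $v_1(s)\le Cn+2\pi n\norm s_\infty\le Cn\Lambda$.
\end{proof}

\end{document}
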